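\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\M}{{\mathcal M}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\bM}{\overline{\mathcal M}}
\newcommand{\rk}{\operatorname{rk}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Stability of pluricanonical Hodge bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study subsheaves of the bundles of $n$-fold differentials on the moduli
space of curves. In large genus we prove that these bundles are slope stable
for all $n$ and stay so on every finite cover. In particular they never
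decompose. For the tangent bundle of the moduli space itself we obtain
stability in every genus $g\geq 3$. A subsheaf determines a vector-valued
modular form, and we bound its weight by restricting it to Teichm\"uller
curves and to curves in the boundary.
\end{abstract}

\maketitle

\begin{section}{Introduction}
For every $n\geq 1$ the spaces $H^0(C,\omega_C^{\otimes n})$ form a vector
bundle $\EE_n$ on the moduli stack $\M_g$ of smooth complex curves of genus
$g\geq 3$. For $n=1$ this is the Hodge bundle $\EE$ and for $n=2$ it is the
cotangent bundle. The Picard group of $\M_g$ is freely generated by
$\lambda=c_1(\EE)$, see \cite{AC}. So a coherent sheaf $F$ has a weight $w(F)$,
given by $c_1(F)=w(F)\lambda$, and a slope $\mu(F)=w(F)/\rk F$, and no
polarization has to be chosen. A vector bundle is called stable if all its
non-zero subsheaves of smaller rank have smaller slope. By Mumford's
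calculation \cite{Mumford} the slope $\mu_n$ of $\EE_n$ is
$$
\mu_1=\frac{1}{g}\, ,\qquad
\mu_n=\frac{6n^2-6n+1}{(2n-1)(g-1)} \quad \text{for $n\geq 2$.}
$$

The positivity of the $\EE_n$ is well understood, see \cite{Fujita,Kollar,CH},
but much less is known about their subsheaves. It was shown recently in
\cite{Patel}, in answer to a question of Chen, that $\EE$ has no non-trivial
sub-bundles, and Patel asks there what happens for $n\geq 2$. Then sub-bundles
can occur. For example, the Wronskian embeds $\det(\EE)$ in $\EE_{g(g+1)/2}$.
This leaves the questions whether $\EE_n$ can decompose, perhaps after
passing to a cover of $\M_g$, and whether it is stable. The closest result
that we know is due to Liu, Sun and Yau \cite{LSY}. They used the
K\"ahler-Einstein metric to show that the logarithmic cotangent bundle of the
Deligne-Mumford compactification $\bM_g$ is stable with respect to its own
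first Chern class. That slope involves the boundary, and the method is tied
to $n=2$.

In this paper we answer both questions in large genus. We prove that there is
a $g_0$ such that \emph{for $g\geq g_0$ and all $n\geq 1$ the bundle $\EE_n$ is
stable on $\M_g$ and on every finite cover of $\M_g$}, ramified or not
(Theorem \ref{main}). In particular, on such a cover it has only scalar
endomorphisms. Moreover, \emph{the tangent bundle of $\M_g$ is stable for every
$g\geq 3$} (Theorem \ref{lown}). The constant $g_0$ depends on the speed of
convergence of a Siegel-Veech constant and we have not made it explicit. The
case of $n\geq 3$ in small genus remains open, and so does the existence of
sub-bundles of $\EE_2$.

The proof uses curves on which $\EE_n$ is unstable. A Teichm\"uller curve
carries a distinguished differential $\omega$, and divisibility by the powers
of $\omega$ defines a destabilizing filtration of $\EE_n$ on it. A subsheaf $F$
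on $\M_g$ does not depend on $\omega$. By differentiating with respect to
$\omega$ we show that $F$ is almost transversal to the filtration, and this
forces its degree to be small. Teichm\"uller curves have cusps, so we also
need a bound of Koecher type at the boundary, and in large genus the cusps
contribute less than what we gain from transversality. The use of a Zariski
dense collection of Teichm\"uller curves to bound effective classes goes back
to Chen \cite{Chen}, and filtrations of the Hodge bundle on Teichm\"uller curves
by orders of vanishing were studied by Yu and Zuo \cite{YZ}. For $n=2$ this
argument does not suffice, and there we combine our boundary estimates with
the theorem of Liu, Sun and Yau.

Throughout we work over $\CC$ and assume $g\geq 3$. Projective bundles
parametrize hyperplanes. An appendix contains an ampleness statement that is
needed for $n=2$.
\end{section}

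\begin{section}{The modular form of a subsheaf}\label{sec-form}
The bundle $\EE_n$ extends to $\bM_g$ as the direct image of the $n$th power of
the relative dualizing sheaf. The Picard group of $\bM_g$ is freely generated
by $\lambda$ and the classes $\delta_i$ of the boundary divisors $\Delta_i$ with
$0\leq i\leq g/2$. We write $\delta=\sum\delta_i$ and $\kappa=12\lambda-\delta$.
By \cite{Mumford} we have
$$
c_1(\EE_n)=\lambda+\binom{n}{2}\kappa=(6n^2-6n+1)\,\lambda-\binom{n}{2}\,\delta\, .
\eqno(1)
$$
The bundles $\EE_n$ are nef: on a complete curve mapping to $\bM_g$ all their
quotients have non-negative degree, see \cite{Fujita} and
\cite[Section 4]{Kollar}. The boundary of the Satake compactification of $\M_g$
has codimension $2$, so any two points of $\M_g$ lie on an irreducible complete
curve. Therefore regular functions on $\M_g$ are constant and non-zero
effective divisors have positive weight.

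By a finite cover we mean a finite surjective morphism $p:\Y\to\M_g$ with $\Y$
normal and irreducible. Regular functions on $\Y$ are again constant. If $p$
has degree $N$ we define the weight of a coherent sheaf $F$ on $\Y$ by
$$
p_*c_1(F)=N\, w(F)\, \lambda\, ,
$$
where $c_1(F)$ is taken on the smooth locus. This defines slope and stability
on $\Y$. The weight is additive and is preserved by passing to a further
cover. It does not decrease under saturation, so stability can be tested on
saturated subsheaves.

Let $V$ be a vector bundle on $\bM_g$ and let $F\subset p^*V$ be a saturated
subsheaf on $\Y$ of rank $r$ with $0<r<\rk V$. We put $W=\wedge^rV$ and let
$u:\PP(W)\to\bM_g$ be the projection. Outside codimension $2$ the sheaf $F$ is a
sub-bundle, and there $\det(F)\subset p^*W$ defines a relative hyperplane in
$\PP(p^*W)$ with class $[\OO(1)]-c_1(F)$. We push it forward to $\PP(W)$ and take
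the closure over $\bM_g$. This gives an effective divisor $D$ with
$$
[D]=[\OO(N)]-N\, u^*(c),\qquad c=w(F)\,\lambda-\sum_i b_i\,\delta_i \eqno(2)
$$
for certain rational numbers $b_i$. As in \cite{vdGK} we apply $u_*$ to the
section $1$ of $\OO(D)$ and get a vector-valued modular form, namely a section
$\chi$ of ${\rm Sym}^N(W)\otimes\OO(-Nc)$. All components of $D$ dominate $\bM_g$,
hence $\chi$ does not vanish along any divisor. Let $U\subset\M_g$ be a dense open
set over which $p$ is \'etale and $F$ is a sub-bundle. For $x\in U$ the value
$\chi(x)$ is the product of Pl\"ucker vectors of the $N$ subspaces
$F_y\subset V_x$ with $p(y)=x$. If $N=1$ then $c$ is the first Chern class of the
saturated extension of $F$ to $\bM_g$, and its coefficients are integers.

\begin{lemma}\label{restrict}
Let $B\to\bM_g$ be a morphism from a smooth complete curve on which $\chi$ is not
identically zero. After replacing $B$ by a finite cover there is a sub-bundle
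$F'\subset V_{|B}$ of rank $r$ with $c\cdot B\leq\deg F'$. If the image of $B$
meets $U$, the general fibre of $F'$ is one of the spaces $F_y$.
\end{lemma}
\begin{proof}
The products of $N$ decomposable vectors form a closed subset of
${\rm Sym}^N(W)$, so all values of $\chi$ are of this form. After a finite base
change $\chi$ factors in this way over the function field of $B$. The factors
define sub-bundles $F_1,\ldots,F_N$ of rank $r$ of $V_{|B}$. The multiplication
map $\bigotimes_j\det(F_j)\to{\rm Sym}^N(W)$ is nowhere zero, so its image is a
line sub-bundle, and $\chi$ maps $\OO(Nc)_{|B}$ into it. Thus
$N\,c\cdot B\leq\sum_j\deg F_j$ and we take for $F'$ an $F_j$ of maximal degree.
The last statement follows from unique factorization.
\end{proof}
\end{section}

\begin{section}{Curves in the boundary}\label{sec-boundary}
In order to bound the $b_i$ we use families in which only the position of the
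node varies.

Let $C$ be a smooth curve of genus $g-1$. The difference map
$C\times C\to{\rm Jac}(C)$ has the diagonal as its fibre over $0$. By pulling
back hyperplane sections that miss $0$ we see that each point outside the
diagonal lies on a complete curve disjoint from the diagonal. Let
$(x,y):K_0\to C\times C$ be the normalization of such a curve, or a finite cover
of it. Both $x$ and $y$ are non-constant. Identifying their graphs $\Gamma_x$ and
$\Gamma_y$ in $K_0\times C$ gives a family of stable curves, hence a morphism
$K_0\to\Delta_0$. The relative dualizing sheaf pulls back to
$\omega_C(\Gamma_x+\Gamma_y)$, and therefore
$$
\kappa\cdot K_0=(2g-4)(\deg x+\deg y)\, .\eqno(3)
$$

For $i\geq 1$ we take smooth curves $C_1$ and $C_2$ of genus $i$ and $g-i$ and a
smooth complete curve $K_i$ with non-constant maps $x:K_i\to C_1$ and
$y:K_i\to C_2$. We glue $K_i\times C_1$ and $K_i\times C_2$ along the graphs and
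get a morphism $K_i\to\Delta_i$.

For each $i\geq 0$ the curves $K_i$ fill a dense open subset of $\Delta_i$. On
$K_i$ the Hodge bundle is an extension of trivial bundles, and $K_i$ does not
meet the other boundary divisors. We thus have
$$
\lambda\cdot K_i=0,\qquad \delta_j\cdot K_i=0\quad (j\neq i),\qquad
\delta_i\cdot K_i=-\kappa\cdot K_i<0\, .\eqno(4)
$$

\begin{lemma}\label{K0}
A subsheaf $G$ of rank $s$ of the restriction of $\EE_n$ to $K_0$ satisfies
$$
\deg G\leq\frac{sn}{2g-4}\ \kappa\cdot K_0\, .
$$
\end{lemma}
\begin{proof}
Choose general points $z_1,\ldots,z_s$ of $C$. Restriction of sections to the
curves $K_0\times\{z_l\}$ maps $G$ injectively to a direct sum of $s$ line bundles
of degree $n(\deg x+\deg y)$. Now use (3).
\end{proof}

\begin{proposition}\label{koecher}
For $V=\EE_n$ the coefficients in $(2)$ satisfy
$$
b_0\leq\frac{rn}{2g-4}\qquad\text{and}\qquad b_i\leq\binom{n}{2}\quad
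\text{for all $i\geq 0$.}
$$
\end{proposition}
\begin{proof}
Since $\chi$ does not vanish along $\Delta_i$ we can apply Lemma \ref{restrict} to
a general $K_i$. By (4) we get $b_i\,\kappa\cdot K_i\leq\deg F'$. The first
inequality now follows from Lemma \ref{K0}. As $\EE_n$ is nef we also have
$\deg F'\leq\deg\EE_n=\binom{n}{2}\,\kappa\cdot K_i$, and this gives the second.
\end{proof}
\end{section}

\begin{section}{Teichm\"uller curves}\label{sec-teich}
The pairs $(C,\omega)$ where $\omega$ is a differential with simple zeros form an
open subset of the total space of $\EE$, the principal stratum. The group
${\rm GL}^+(2,\mathbb R)$ acts on it, and the closed orbits give rise to the
Teichm\"uller curves. For the following facts we refer to
\cite[Sections 3 and 4]{CM}. After completion and a finite base change a
Teichm\"uller curve yields a family $f:X\to B$ of stable curves over a smooth
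complete curve with a line sub-bundle $\eta\subset\EE_{|B}$ of degree $e>0$,
spanned by the differential. On a singular fibre the differential has a pole at
every node and still has simple zeros. So there are no separating nodes, and
$$
\omega_f=f^*\eta\otimes\OO(Z)
$$
with $Z$ a sum of $2g-2$ disjoint sections that avoid the nodes. We call such a
family, and any finite base change of it, a Teichm\"uller family. We write
$\lambda_B=\lambda\cdot B$ and $\delta_B=\delta\cdot B=\delta_0\cdot B\geq 0$.

By adjunction $\omega_f$ has degree $e/2$ on each component of $Z$, and each
component has self-intersection $-e/2$. This gives
$$
\kappa\cdot B=3(g-1)\,e,\qquad 12\,\lambda_B=3(g-1)\,e+\delta_B\, .\eqno(5)
$$
On $B$ we filter $\EE_n$ by
$$
V^j=f_*\big(\omega_f^{\otimes n}(-jZ)\big)=\eta^{j}\otimes\EE_{n-j}
\qquad (0\leq j\leq n),
$$
where $\EE_0=\OO_B$. We put $V^{n+1}=0$ and $G_j=V^j/V^{j+1}$. Note that
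$G_n=\eta^n$.

\begin{lemma}\label{graded}
The sheaf $G_j$ is contained in a direct sum of $2g-2$ line bundles of degree
$(n+j)e/2$, with equality for $j\leq n-3$. For $n\geq 2$ a quotient of rank $s$ of
$G_{n-2}$ or of $G_{n-1}$ has degree at least $s(n-1)e$.
\end{lemma}
\begin{proof}
Restriction to $Z$ gives the exact sequence
$$
0\to G_j\to f_*\big(\omega_f^{\otimes n}(-jZ)_{|Z}\big)\to
\eta^{j+1}\otimes R^1f_*\omega_f^{\otimes(n-j-1)}\to
\eta^{j}\otimes R^1f_*\omega_f^{\otimes(n-j)}\, .
$$
The second term is the required direct sum and the third vanishes for
$j\leq n-3$. For $j=n-2$ the third term is $\eta^{n-1}$ and the fourth vanishes.
So $G_{n-2}$ has slope $(n-1)e$ and lies in a semistable bundle of the same
slope, hence it is semistable. Finally,
$G_{n-1}=\eta^{n-1}\otimes(\EE/\eta)$ and $\EE$ is nef.
\end{proof}

We need Teichm\"uller families for which $\delta_B/e$ is small compared to $g$.
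The ratio $\lambda_B/e$ is the sum of the non-negative Lyapunov exponents of the
Teichm\"uller curve. By Eskin, Kontsevich and Zorich \cite{EKZ} the
corresponding sum for the principal stratum equals
$$
\frac{g-1}{4}+\frac{\pi^2}{3}\,\gamma_g\, ,
$$
with $\gamma_g$ the area Siegel-Veech constant of the stratum. Chen, M\"oller
and Zagier \cite{CMZ} proved that $\gamma_g$ tends to $1/2$ for $g\to\infty$. We
can therefore fix a $g_0$ such that
$$
48\,\pi^2\,\gamma_g<g-2\qquad\text{for all $g\geq g_0$.}\eqno(6)
$$

\begin{proposition}\label{dense}
Let $T$ be a proper Zariski closed subset of the total space of $\EE$ over
$\M_g$. There is a Teichm\"uller family whose general member $(C,\omega)$ does not
lie in $T$. If $g\geq g_0$ we can choose it such that
$$
\delta_B<\frac{g-2}{12}\, e\, .\eqno(7)
$$
\end{proposition}
\begin{proof}
The differentials with relative periods in $\QQ(\sqrt{-1})$ are dense in the
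stratum and have closed orbits. This gives the first statement. By Eskin,
Mirzakhani and Mohammadi \cite{EMM} there are only countably many proper orbit
closures in the stratum, and a sequence of closed orbits becomes
equidistributed if each proper orbit closure contains only finitely many of its
members. We get such a sequence by letting the $m$th orbit pass through a point
outside $T$ and outside the first $m$ proper orbit closures. Along an
equidistributing sequence the Lyapunov exponents converge to those of the
stratum, by Bonatti, Eskin and Wilkinson \cite{BEW}. In view of (5) this means
that $\delta_B/e$ tends to $4\pi^2\gamma_g$. Now use (6).
\end{proof}

\begin{remark}
This is the only place where the genus has to be large. The inequality in (6)
holds for every $g\geq 239$ with $\gamma_g\leq 1/2$. One can also get (7) in large
genus from the recent theorem of Bakker and Grushevsky \cite{BG} that the slope
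of $\bM_g$ tends to $0$, by including a divisor of small slope in $T$.
\end{remark}
\end{section}

\begin{section}{The Case of the Hodge Bundle and the Cotangent Bundle}
In this section we take $n=1$ or $n=2$ and work on $\M_g$ itself. Let
$F\subset\EE_n$ be a non-zero saturated subsheaf with quotient $Q$ of rank $q>0$
and weight $w$. We have to show that $w>q\,\mu_n$. With $c$ as in (2) we put
$$
c'=c_1(\EE_n)-c=w\,\lambda-\sum_i b_i'\,\delta_i\, .
$$
The coefficients are integers, and $b_i'\geq 0$ by (1) and Proposition
\ref{koecher}. On a curve $B$ as in Lemma \ref{restrict} the bundle
$Q'=\EE_n/F'$ has rank $q$ and satisfies
$$
c'\cdot B\geq\deg Q'\geq 0\, .\eqno(8)
$$

\begin{lemma}\label{w1}
We have $w\geq 1$.
\end{lemma}
\begin{proof}
By Noether's theorem the powers $\omega^n$ span $H^0(C,\omega_C^{\otimes n})$ for
non-hyperelliptic $C$. So for general $(C,\omega)$ the element $\omega^n$ does not
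lie in the fibre of $F$, and Proposition \ref{dense} provides a Teichm\"uller
family on which $\eta^n\to Q'$ is injective. The cokernel is a quotient of
$\EE_n$, so $w\,\lambda_B\geq c'\cdot B\geq\deg Q'\geq ne>0$.
\end{proof}

This settles the case $n=1$. From now on $n=2$. On a stable curve with one node
the sections of $\omega^{\otimes 2}$ that vanish at the node are the quadratic
differentials on the normalization with at most simple poles at the two points
over the node. They form the kernel of the residue map $\EE_2\to\OO$.

\begin{lemma}\label{b=0}
If $b_1'=0$ then $q\leq 2$. If $b_i'=0$ for some $i\neq 1$ then $q=1$, and on a
general $K_i$ the quotient map $\EE_2\to Q'$ is the residue map.
\end{lemma}
\begin{proof}
For a curve $C$ of genus at least $2$ let $P_C$ be the bundle on $C$ with fibre
$H^0(C,\omega_C^{\otimes 2}(z))$ at $z$. It is ample, see the appendix,
Section \ref{app}. On $K_i$ consider the sub-bundle $A$ of $\EE_2$ given by
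$$
x^*P_C+y^*P_C\quad (i=0),\qquad y^*P_{C_2}\quad (i=1),\qquad
x^*P_{C_1}\oplus y^*P_{C_2}\quad (i\geq 2)\, .
$$
It is ample. It has corank $2$ for $i=1$ and is the kernel of the residue map
otherwise. If $b_i'=0$ then $\deg Q'=0$ by (4) and (8). A non-zero image of $A$ in
$Q'$ would have positive degree, while its cokernel has non-negative degree
because $\EE_2$ is nef. Hence $A$ maps to zero in $Q'$.
\end{proof}

\begin{theorem}\label{lown}
For every $g\geq 3$ the Hodge bundle and the cotangent bundle of $\M_g$ are
stable. Hence so is the tangent bundle.
\end{theorem}
\begin{proof}
It remains to prove $w>13q/(3g-3)$ for $n=2$. We distinguish three cases.

\textbf{Case 1.} All $b_i'$ are positive. The bundle $\EE_2$ is the logarithmic
cotangent bundle of $\bM_g$ and its first Chern class $H=13\lambda-\delta$ is ample
by \cite{CH}. By \cite{LSY} it is stable with respect to $H$. This gives
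$$
\Big(w-\frac{13\,q}{3g-3}\Big)\,\lambda\cdot H^{3g-4}\geq
\sum_i\Big(b_i'-\frac{q}{3g-3}\Big)\,\delta_i\cdot H^{3g-4}\, .
$$
The $b_i'$ are integers and $q<3g-3$, so the right hand side is positive.

\textbf{Case 2.} We have $b_1'=0$ and $b_0'>0$. Attach a pencil of plane cubics
to a general pointed curve of genus $g-1$. These families fill $\Delta_1$, and
$\lambda,\delta_0,\delta_1$ have degrees $1,12,-1$ on them, while the other
$\delta_i$ have degree $0$. So (8) gives $w\geq 12\,b_0'\geq 12$. This suffices,
as $q\leq 2$.

\textbf{Case 3.} We have $b_i'=0$ for some $i\neq 1$. Then $q=1$ and for $g\geq 6$
we conclude by Lemma \ref{w1}. For $g\leq 5$ we show that $w\geq 4$. The map
$\EE_2\to\OO(c')$ does not vanish along $\Delta_i$, and by Lemma \ref{b=0} it
factors there through the residue. So the pull back of $\OO(c')$ to
$\bM_{g-1,2}$ or to $\bM_{i,1}\times\bM_{g-i,1}$ has a non-zero section. Since
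$b_i'=0$ and $b_j'\geq 0$ for all $j$, the same holds for $\OO(w\lambda)$. We thus
get a non-zero section of $\OO(w\lambda)$ on $\bM_h$ for some $h\leq 4$. Take the
least $h\geq 1$ for which such a section exists, where we read $\bM_{1,1}$ for
$h=1$. If $h=1$ it is an elliptic modular form of level one and positive weight,
so $w\geq 4$. If $h\geq 2$ it vanishes on $\Delta_0$ by the minimality of $h$. The
general curve of genus $h\leq 4$ moves in a Lefschetz pencil on a K3 surface, on
which $\lambda$ and $\delta_0$ have degrees $h+1$ and $6h+18$. Hence $w>6$.
\end{proof}
\end{section}

\begin{section}{The position of a subspace}
We now fix a non-hyperelliptic curve $C$ and a subspace
$L\subset H^0(C,\omega_C^{\otimes n})$, and compare $L$ with the filtration by the
powers of a general differential $\omega$. Let $Z$ be the divisor of $\omega$. For
$0\leq j\leq n$ we put
$$
L^j_{\omega}=\{s\in H^0(C,\omega_C^{\otimes(n-j)}):\ \omega^js\in L\}\, ,
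\qquad d_j=\dim L^j_{\omega}-\dim L^{j+1}_{\omega}\, ,
$$
with $L_{\omega}^{n+1}=0$. Then $d_j$ is the dimension of the restriction of
$L^j_{\omega}$ to $Z$. In particular $d_j\leq 2g-2$, and $\sum_j d_j=\dim L$.

\begin{lemma}\label{growth}
Let $\omega$ be general. If $j\geq 1$ and $d_j>0$ then
$$
d_{j-1}\geq\min(d_j+g-2,\ 2g-2)\, .
$$
\end{lemma}
\begin{proof}
Over a dense open subset of $H^0(C,\omega_C)$ the spaces $L^j_{\omega}$ form a
vector bundle. So for $s\in L^j_{\omega}$ and $\alpha\in H^0(C,\omega_C)$ we can
extend $s$ to a holomorphic family $s_t\in L^j_{\omega+t\alpha}$. The element
$(\omega+t\alpha)^js_t$ lies in the fixed space $L$, and so does its derivative
$$
\omega^{j-1}(j\,\alpha\, s+\omega\,\dot{s})
$$
at $t=0$. Therefore the restriction of $L^{j-1}_{\omega}$ to $Z$ contains all
products $(\alpha s)_{|Z}$.

We finish by Castelnuovo's argument. The monodromy group of the general
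hyperplane section $Z$ of the canonical curve is the full symmetric group, see
\cite[Ch.\ III, \S 1]{ACGH}. Some $d_j$ points of $Z$ impose independent conditions
on $L^j_{\omega}$, hence any $d_j$ points do. Similarly, any $g-1$ points impose
independent conditions on $H^0(C,\omega_C)$. Let $\Sigma\subset Z$ consist of
$\min(d_j+g-2,2g-2)$ points and let $z\in\Sigma$. We split $\Sigma-\{z\}$ into a set
of at most $d_j-1$ points and a set of at most $g-2$ points. We choose $s$
vanishing on the first and $\alpha$ vanishing on the second, both non-zero at
$z$. Then $\alpha s$ vanishes on $\Sigma-\{z\}$ and not at $z$. So the products span
a space of dimension at least $\#\Sigma$.
\end{proof}

\begin{corollary}\label{position}
Let $n\geq 2$, let $L$ be a non-zero proper subspace and let $\omega$ be general.
If $k$ is the largest index with $d_k>0$, then $k\leq n-1$ and
$d_0\geq d_1\geq\cdots\geq d_k$. Moreover, as far as the indices are non-negative,
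$$
d_{k-1}\geq g-1,\qquad d_{k-2}\geq 2g-3,\qquad d_j=2g-2\quad\text{for $j\leq k-3$.}
$$
\end{corollary}
\begin{proof}
The inequalities follow from Lemma \ref{growth}. For $k=n$ they would give
$\dim L\geq (2n-1)(g-1)$.
\end{proof}
\end{section}

\begin{section}{The Case of Higher Differentials}
Here we assume $n\geq 3$ and $g\geq g_0$. Let $p:\Y\to\M_g$ be a finite cover and
$F\subset p^*\EE_n$ a saturated subsheaf of rank $r$. We write
$$
R=\rk\EE_n=(2n-1)(g-1),\qquad q=R-r
$$
and assume that $r$ and $q$ are positive.

The numbers $d_j$ associated to the subspace $F_y$ and a differential $\omega$ are
constant for $(y,\omega)$ in a dense open subset of the total space of $p^*\EE$, and
there they satisfy Corollary \ref{position}. We apply Proposition \ref{dense} to
the image of the complement, together with the part of $\EE$ outside $U$, and then
we apply Lemma \ref{restrict}. We obtain a Teichm\"uller family satisfying (7) and
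a sub-bundle $F'$ of $\EE_n$ on $B$ with
$$
w(F)\,\lambda_B-b_0\,\delta_B\leq\deg F'\, ,\eqno(9)
$$
such that the image of $F'\cap V^j$ in $G_j$ has rank $d_j$.

Let $\nu=\deg(\EE_n)/R$ be the slope of $\EE_n$ on $B$. By (1) and (5) we have
$$
\nu=\Big(\frac{3(2n-1)}{8}-\frac{1}{8(2n-1)}\Big)e+\frac{\delta_B}{12(2n-1)(g-1)}\, .
$$
Since $n\geq 3$ and $0\leq\delta_B\leq 3(g-1)e/2$ this implies
$$
\Big(\frac{3n}{4}-\frac{2}{5}\Big)e\ \leq\ \nu\ \leq\
\Big(\frac{3n}{4}-\frac{3}{8}\Big)e\, .\eqno(10)
$$

\begin{lemma}\label{margin}
We have
$$
r\,\nu-\deg F'\geq\frac{r\,q\,e}{40\,(g-1)}\, .
$$
\end{lemma}
\begin{proof}
Let $k$ be as in Corollary \ref{position} and put $q_j=\rk G_j-d_j$. Then
$\sum_jq_j=q$, and we have $q_{k-1}\leq g-1$, $q_{k-2}\leq 1$ and $q_j=0$ for
$j\leq k-3$.

Suppose first that $k\leq n-2$. As the $d_j$ do not increase we have
$\sum_j j\,d_j\leq rk/2$, and Lemma \ref{graded} gives
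$$
\deg F'\leq\frac{e}{2}\sum_{j=0}^k(n+j)\,d_j\leq r\Big(\frac n2+\frac k4\Big)e\, .
$$
With (10) and $n-k\geq 2$ we find
$$
r\,\nu-\deg F'\geq r\Big(\frac{n-k}{4}-\frac25\Big)e\geq r\,\frac{n-k}{20}\,e\, .
$$
On the other hand $\sum_{j\geq k}q_j\leq\rk V^k-1=(2n-2k-1)(g-1)-1$. Adding
$q_{k-1}$ and $q_{k-2}$ we get $q\leq 2(n-k)(g-1)$, and the result follows.

Suppose now that $k=n-1$. The images of the $V^j$ filter $Q'=\EE_n/F'$, and the
$j$th graded piece is a quotient of $G_j$ of rank $q_j$. Here $q_n=1$,
$q_{n-3}\leq 1$ and $q_j=0$ for $j\leq n-4$. By Lemma \ref{graded} we obtain
$$
\deg Q'\geq q(n-1)e+e-\frac e2\geq q(n-1)e\, .
$$
With (10) and $n\geq 3$ this yields
$$
r\,\nu-\deg F'=\deg Q'-q\,\nu\geq q\,\frac{2n-5}{8}\,e\geq q\,\frac{2n-1}{40}\,e
=\frac{R\,q\,e}{40\,(g-1)}\, ,
$$
and we have $R>r$.
\end{proof}

\begin{proposition}\label{highn}
For $g\geq g_0$ and $n\geq 3$ the pull back of $\EE_n$ to any finite cover of $\M_g$
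is stable.
\end{proposition}
\begin{proof}
By (1) we have $\nu=\mu_n\lambda_B-\binom n2\delta_B/R$. So (9) and Lemma
\ref{margin} give
$$
\big(w(F)-r\mu_n\big)\,\lambda_B\leq
\Big(b_0-\frac rR\binom n2\Big)\delta_B-\frac{r\,q\,e}{40\,(g-1)}\, .\eqno(11)
$$
We average the two bounds for $b_0$ of Proposition \ref{koecher} with weights
$q/R$ and $r/R$. Since $n/(2n-1)\leq 3/5$ we get
$$
b_0-\frac rR\binom n2\leq\frac qR\cdot\frac{rn}{2g-4}\leq
\frac{3\,r\,q}{10\,(g-1)(g-2)}\, .
$$
By (7) the right hand side of (11) is therefore negative. As $\lambda_B>0$ we
conclude that $\mu(F)<\mu_n$.
\end{proof}
\end{section}

\begin{section}{Endomorphisms and finite covers}
It remains to pass from $\M_g$ to its covers for $n=1$ and $n=2$. We first exclude
a splitting.

\begin{lemma}\label{endo}
Let $g\geq g_0$ and $n\leq 2$. For every finite cover $p$ the endomorphisms of
$p^*\EE_n$ are scalars.
\end{lemma}
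\begin{proof}
Let $\varphi$ be an endomorphism that is not a scalar. Regular functions on $\Y$
are constant, so $\varphi_y$ is not a scalar for general $y$. The powers $\omega^n$
form an irreducible set that spans the fibre, so they do not all lie in the union
of the eigenspaces. Thus $\omega^n$ is not an eigenvector of $\varphi_y$ for general
$(y,\omega)$.

We apply Section \ref{sec-form} to $V=\mathcal{E}nd(\EE_n)$ and the saturation $F$
of $\OO\cdot\varphi$. We have $w(F)\geq 0$. On a general $K_0$ Lemma \ref{restrict}
gives a line bundle $F'$ of degree at least $b_0\,\kappa\cdot K_0$ with a non-zero
map $F'\otimes\EE_n\to\EE_n$. Since $\EE_n$ is nef the image has slope at least
$\deg F'$, and Lemma \ref{K0} shows that $b_0\leq n/(2g-4)\leq 1/(g-2)$.

By Proposition \ref{dense} and Lemma \ref{restrict} we now find a Teichm\"uller
family satisfying (7) and a line bundle $F'$ on $B$ with
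$\deg F'\geq-b_0\,\delta_B>-e/12$, together with a non-zero map
$F'\otimes\eta^n\to\EE_n/\eta^n$. But by Lemma \ref{graded} a line bundle contained
in $\EE_n/\eta^n$ has degree at most $ne-e/2$, a contradiction.
\end{proof}

\begin{theorem}\label{main}
Let $g\geq g_0$. For every $n\geq 1$ and every finite cover $p:\Y\to\M_g$ the bundle
$p^*\EE_n$ is stable. Its endomorphisms are scalars, and in particular it is
indecomposable.
\end{theorem}
\begin{proof}
For $n\geq 3$ stability is Proposition \ref{highn}. Let $n\leq 2$ and suppose that
$p^*\EE_n$ is not stable. We may assume that $p$ is Galois, and we use the standard
descent argument. The slopes of subsheaves are bounded above and have bounded
denominators. Choose a subsheaf $F$ of maximal slope $\mu'\geq\mu_n$, and of
minimal rank among these. Then $\rk F<\rk\EE_n$. Take a maximal collection of
Galois conjugates of $F$ whose sum $S$ is direct. Any conjugate $F^{\sigma}$ meets
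$S$ non-trivially, and
$$
w(F^{\sigma}\cap S)=w(F^{\sigma})+w(S)-w(F^{\sigma}+S)\geq
\mu'\,\rk(F^{\sigma}\cap S)\, .
$$
By the minimality of the rank, $F^{\sigma}$ is generically contained in $S$. So the
generic fibre of $S$ is Galois invariant and comes from a saturated subsheaf of
$\EE_n$ of slope at least $\mu'$. By Theorem \ref{lown} this subsheaf is $\EE_n$
itself and $\mu'=\mu_n$. Then $S$ and $p^*\EE_n$ have the same rank and weight, so
they agree outside codimension $2$. As $\Y$ is normal, the projection to a summand
of $S$ extends to an endomorphism of $p^*\EE_n$. This contradicts Lemma \ref{endo}.

Finally, subtract from an endomorphism one of its eigenvalues at some point. The
determinant of the result is constant, hence zero. If the result were non-zero,
its kernel and its image would both have slope less than $\mu_n$, which is
impossible.
\end{proof}

We close with a consequence for the compactification, where there are many
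polarizations. Recall that $t\lambda-\delta$ is ample for $t>11$ by \cite{CH}.

\begin{corollary}
For every $g\geq 3$ the tangent bundle of $\bM_g$ is stable with respect to
$t\lambda-\delta$ if $t$ is sufficiently large. For $g\geq g_0$ the same holds for
each $\EE_n$.
\end{corollary}
\begin{proof}
Let $V$ be a vector bundle on $\bM_g$ that is stable on $\M_g$. For a non-zero
saturated subsheaf $F$ of smaller rank put $\xi=c_1(F)/\rk F-c_1(V)/\rk V$. We have
$\lambda^{3g-4}\cdot\delta_i=0$ and $\lambda^{3g-3}>0$, and weights on $\M_g$ are
integers. Hence $\xi\cdot\lambda^{3g-4}\leq-\lambda^{3g-3}/(\rk V)^2$. The numbers
$\xi\cdot\lambda^j\kappa^{3g-4-j}$ are bounded above independently of $F$, because
$V^{\vee}\otimes\OO(m\kappa)$ is nef for some $m$. So
$\xi\cdot(s\lambda+\kappa)^{3g-4}<0$ for all $F$ once $s$ is large.
\end{proof}
\end{section}

\begin{section}{Appendix on an ample bundle}\label{app}
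Let $C$ be a smooth curve of genus $h\geq 2$. Let $p_1,p_2$ be the projections of
$C\times C$ and $\Gamma$ the diagonal. The bundle used in Lemma \ref{b=0} is
$P_C=p_{1*}\big(p_2^*\omega_C^{\otimes 2}(\Gamma)\big)$. Restriction to $\Gamma$ gives
the exact sequence
$$
0\to H^0(C,\omega_C^{\otimes 2})\otimes\OO_C\to P_C\to\omega_C\to 0\, .
$$

\begin{proposition}
The bundle $P_C$ is ample.
\end{proposition}
\begin{proof}
By Hartshorne's criterion \cite{Hartshorne} it suffices to show that every non-zero
quotient bundle $Q$ has positive degree. Let $I\subset Q$ be the image of the trivial
sub-bundle. Then $\deg I\geq 0$, and $Q/I$ is a quotient of $\omega_C$, so it is zero
or has positive degree. If $\deg Q\leq 0$ it follows that $Q=I$ is globally
generated of degree $0$, hence trivial. Then $H^0(C,P_C^{\vee})\neq 0$, and by
duality
$$
H^1(C,P_C\otimes\omega_C)=H^1(C\times C,\ \omega_{C\times C}\otimes M)\neq 0
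\qquad\text{with}\quad M=p_2^*\omega_C(\Gamma)\, .
$$
But $M\cdot\Gamma=0$ and $M^2=2h-2>0$, so $M$ is nef and big. This contradicts the
Kodaira-Ramanujam vanishing theorem.
\end{proof}
\end{section}

\end{document}
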